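\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\VV}{\mathcal V}
\newcommand{\mm}{\mathsf m}
\newcommand{\av}{\mathsf a}
\newcommand{\scal}[2]{\langle #1\mid #2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\prox}{prox}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}

\title[A convex comparison theorem for Haar matrices]{A Convex Comparison Theorem for Haar Matrices\\ and Kabashima's Replica Formula}
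\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a counterpart of the convex Gaussian min-max theorem for Haar orthogonal matrices. In a convex program, a constraint $y=Ox$ with $O$ Haar distributed can be replaced by two second-order cone constraints that involve only two random unit vectors. The comparison is nonasymptotic, concerns the law of the minimizer itself, and needs no separability. Its proof averages over the quadratic shifts that Brice\~no-Arias and Rold\'an used to speed up Peaceman--Rachford splitting. As an application, we prove Kabashima's replica formula for convex generalized linear models with rotationally invariant designs. For general losses it was known only under large strong convexity or an unproved concentration hypothesis, with existence and uniqueness for the replica equations assumed. We remove the first two restrictions, prove uniqueness, and prove existence under explicit conditions.
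\end{abstract}

\maketitle

\section{Introduction}

We study convex programs whose variables are coupled through independent random rotations.

\begin{problem}\label{prob:main}
Let $\HH_0$ be a Euclidean space, let $n_1,\dots,n_k\ge3$, and set $\HH=\HH_0\times\prod_{j=1}^k(\R^{n_j}\times\R^{n_j})$, with elements $z=(z_0,x_1,y_1,\dots,x_k,y_k)$. Let $O_j$ be independent Haar matrices in $\mathrm O(n_j)$ and let $F\colon\HH\to\R$ be convex. Describe the value and the solutions of
\begin{equation}\label{e:PO}
\underset{z\in L}{\rm minimize}\quad F(z),\qquad L=\{z\in\HH\mid y_j=O_jx_j\text{ for every }j\}.
\end{equation}
\end{problem}

Since $F$ may contain deterministic matrices, this includes regularized estimation with a design $A=O_2^\top\Sigma O_1$ of arbitrary spectrum, a standard model in statistics and signal processing.

For Gaussian matrices the question is answered by the convex Gaussian min-max theorem (CGMT) \cite{Gordon,Stojnic,TOH}, which replaces the matrix by two random vectors. We know of no such theorem for Problem~\ref{prob:main}. Tropp's comparison of Haar and Gaussian matrices \cite{Tropp} is one-sided and does not identify solutions. The kinematic formula of \cite{ALMT} decides when two cones intersect. In \cite{TH}, the generalized Lasso with a flat spectrum is reduced to the CGMT.

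For general spectra, the answer for generalized linear models was predicted by Kabashima \cite{Kab} with the replica method; see also \cite{TK}. Rigorous results for convex estimators rely on vector approximate message passing (VAMP) \cite{RSF}. Gerbelot, Abbara, and Krzakala \cite{GAK} proved the prediction when the strong convexity parameter is large enough. Below that threshold they need a concentration hypothesis, whose proof they leave open. In both regimes they assume that the replica equations have a unique solution. For the \emph{square loss}, the threshold of \cite{GAK0} was removed by Li and Sur \cite{LS} for a class of penalties, and by Tan, Yang, and Rush \cite{TYR} for general penalties with a positive ridge term. In other directions, \cite{LAP} extends the state evolution of VAMP to discontinuous proximity operators, and \cite{OAI} computes the free energy of a spherical perceptron with bounded activation and rotationally invariant disorder.

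We compare \eqref{e:PO} with the minimization of $F$ over the convex cone
\begin{equation}\label{e:K}
K=\big\{z\in\HH\ \big|\ \|x_j-\scal{x_j}{g_j}g_j\|\le\scal{y_j}{h_j},\ \ \|y_j-\scal{y_j}{h_j}h_j\|\le\scal{x_j}{g_j}\ \text{ for every }j\big\},
\end{equation}
where all the $g_j,h_j\in\R^{n_j}$ are independent uniform unit vectors. Up to an explicit weight, the law of the minimizer on $L$ is dominated by $\prod_j\sqrt{2\pi n_j}$ times the law of the minimizer on $K$. This transfers optimal values and the location of all near-minimizers from $K$ to $L$ (Theorem~\ref{t:main}). Kabashima's formula follows (Theorem~\ref{t:kab}), including for $\ell_1$-penalized logistic regression, support vector machines, and quantile regression.

The proof starts from an idea of Brice\~no-Arias and Rold\'an \cite{BR}: moving quadratic terms between two functions, or between their conjugates, gives a family of Peaceman--Rachford schemes for one problem. Let $F(x,y)=f_1(x)+f_2(y)$, let $x$ minimize $f_1+f_2\circ O$, and set $u=\nabla f_1(x)$. Moving $\eta\|\cdot\|^2/2$ between the conjugates turns the step-size $\tau$ into the pair $\tau\pm\eta$. At the fixed point, the proximity operators of $f_1$ and $f_2$ are evaluated at
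\begin{equation}\label{e:PRS}
x+(\tau+\eta)u\qquad\text{and}\qquad O\big(x-(\tau-\eta)u\big).
\end{equation}
Whenever $x+(\tau+\eta)u\perp x-(\tau-\eta)u$, the directions $g,h$ of the vectors \eqref{e:PRS} define a cone $K$ on which $F$ has the same minimizer as on $L$. In \cite{BR} the shift is chosen to minimize a contraction factor. Here we integrate over it. A Beta integral in $p=(\tau+\eta)/(2\tau)$ then produces exactly the binomial weights of a Haar average.

Section~\ref{sec:2} collects notation and standard facts. The comparison is proved in Section~\ref{sec:3} and applied in Section~\ref{sec:4}. The Appendix treats solvability of the replica equations.

\section{Notation and preliminaries}\label{sec:2}

We write $n=\min_jn_j$, $d=\dim\HH$, $\BB$ for the closed unit ball of $\HH$, and $P_C$ for the projection onto a closed convex set $C$. As in \cite{BR}, $F_\delta=F+\frac\delta2\|\cdot\|^2$. Conjugates, subdifferentials, and proximity operators are as in \cite{BC}. If $G$ is $\delta$-strongly convex and $\bar z$ minimizes it on $C$, then
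\begin{equation}\label{e:growth}
(\forall z\in C)\quad G(z)\ge G(\bar z)+\tfrac\delta2\|z-\bar z\|^2,
\end{equation}
and the minimizer of $G-\scal w\cdot$ on $C$ is $\delta^{-1}$-Lipschitz in $w$. The quadratic Wasserstein distance is $\mathsf W_2$. Convergence in $\mathsf W_2$ is equivalent to weak convergence together with convergence of second moments.

Let $\omega_n$ be the area of the unit sphere of $\R^n$. A pair $(x,u)$ of vectors in $\R^n$ has \emph{type} $(r,q,\phi)$ if its norms are $r,q>0$ and its angle is $\phi\in\,]0,\pi[$. By polar coordinates, Lebesgue measure on such pairs is obtained by drawing the type from
\begin{equation}\label{e:polar}
\omega_n\omega_{n-1}\,\Delta^{n-2}\,rq\,dr\,dq\,d\phi,\qquad\Delta=rq\sin\phi,
\end{equation}
and then rotating uniformly. Log-convexity of $\Gamma$ gives
\begin{equation}\label{e:const}
(n-1)\,\omega_n/\omega_{n-1}=2\sqrt\pi\,\Gamma(\tfrac{n+1}2)/\Gamma(\tfrac n2)\le\sqrt{2\pi n}.
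\end{equation}

The product of spheres carrying $(g_j,h_j)_j$ has Ricci curvature at least $n-2$, so the L\'evy--Gromov inequality reads as follows.

\begin{theorem}[{\cite[Theorem~2.4]{Ledoux}}]\label{t:levy}
Given a Borel set of probability at least $1/2$, the probability that $(g_j,h_j)_j$ is at Euclidean distance at least $t$ from it is at most $e^{-(n-2)t^2/2}$.
\end{theorem}

If two such tuples are at distance at most $t$, rotating each vector onto its counterpart shows that their cones $K,K'$ satisfy
\begin{equation}\label{e:rot}
K'=RK\quad\text{for an orthogonal map $R$ with }\|R-I\|\le t.
\end{equation}

\section{Main results}\label{sec:3}

\begin{definition}
Let $S$ be a positive semidefinite matrix on $\R^m\times\R^m$. Let $c_i$ be the sum of its principal minors that use $i$ indices of the first block and $m-i$ of the second. We set $\mathcal P_S(p)=\sum_{i=0}^mc_i\,p^i(1-p)^{m-i}$.
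\end{definition}

The $c_i$ are coefficients of the polynomial $(s,t)\mapsto\det(I+S\diag(sI,tI))$, so they do not depend on the orthonormal bases of the two blocks. The first item below uses the orthogonality of minors that underlies finite free convolution \cite{MSS}.

\begin{proposition}\label{p:det}
For $S$ as above, we have:
\begin{enumerate}
\item\label{p:det1} If $O$ is Haar in $\mathrm O(m)$ and $B\colon x\mapsto(x,Ox)$, then $\E\det(B^\top SB)=(m+1)\int_0^1\mathcal P_S(p)\,dp$.
\item\label{p:det2} If $a,b,\lambda,\mu>0$ and $\Delta=a\lambda+b\mu$, then
$\det\big(S\diag(bI,aI)+\diag(\lambda I,\mu I)\big)\ge\Delta^m\mathcal P_S(b\mu/\Delta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\ref{p:det1}: Expand by the Cauchy--Binet formula. The maximal minor of $B$ with rows $J_1$ in the first block and $J_2$ in the second is $\pm\det O_{J_2,J_1^c}$. Distinct minors of $O$ are orthogonal in $L^2$, because the law of $O$ is invariant under sign changes of rows and columns. For fixed $J_2$ the squared minors sum to one and have the same law, so each has mean $\binom m{|J_1|}^{-1}$. Thus the expectation is $\sum_ic_i\binom mi^{-1}$. Finally, $\binom mi^{-1}=(m+1)\int_0^1p^i(1-p)^{m-i}dp$.

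\ref{p:det2}: The determinant is the sum over all $(J_1,J_2)$ of the corresponding principal minor of $S$ times $b^{|J_1|}\lambda^{m-|J_1|}a^{|J_2|}\mu^{m-|J_2|}$. All terms are nonnegative. Keep those with $|J_1|+|J_2|=m$.
\end{proof}

The next result is the core of the paper. Its proof is a change of variables of Kac--Rice type; see \cite{AMS} for the use of such formulas in Gaussian empirical risk minimization.

\begin{proposition}\label{p:exact}
In Problem~\ref{prob:main}, let $F$ be strongly convex with Lipschitz gradient, and let $z_C$ be its minimizer on $C$. Let $\sigma_j(z)$ be the sine of the angle between $x_j$ and $\nabla_{x_j}F(z)$, set to $0$ if either vector vanishes. Then, for every Borel function $\Phi\ge0$,
\begin{equation}\label{e:exact}
\E\Big[\Phi(z_L)\prod_{j=1}^k\sigma_j(z_L)\Big]\le\Big(\prod_{j=1}^k\sqrt{2\pi n_j}\Big)\,\E\,\Phi(z_K).
\end{equation}
\end{proposition}

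\begin{proof}
Assume first that $k=1$, $\HH_0=\{0\}$, and $F$ is $C^2$. Set $m=n-2$ and let $z_C(w)$ minimize $F-\scal w\cdot$ on $C$.

A \emph{configuration} consists of two pairs $(x,u)$ and $(y,v)$ of the same type $(r,q,\phi)$. We attach to it
\[
z=(x,y),\qquad w=\nabla F(z)+(-u,v),\qquad H=\nabla^2F(z),
\]
and the orthogonal decomposition $\R^{2n}=T\oplus E\oplus T'$, where
\[
T=\spn\{(x,y),(u,v)\},\quad E=\{x,u\}^\perp\times\{y,v\}^\perp,\quad T'=\spn\{(-x,y),(-u,v)\}.
\]
Let $H_0$ be the compression of $H$ to $T$. Let $S$ be the Schur complement of $H_0$ in the compression of $H$ to $T\oplus E$; it is positive definite on $E\cong\R^m\times\R^m$. Define a measure $\Theta$ on configurations by drawing the type from $\Delta^mrq\,dr\,dq\,d\phi$, rotating the two pairs independently and uniformly, and weighting by $4\det H_0$. Fix a Borel function $\Psi(z,w)\ge0$.

\emph{The graph.} Fix $O$ and take $(y,v)=(Ox,Ou)$. Since $L^\perp=\{(-u,Ou)\mid u\in\R^n\}$, the map $(x,u)\mapsto w$ is a $C^1$ bijection of $\R^{2n}$, and $z_L(w)=z$. With $B\colon x\mapsto(x,Ox)$, its differential is block triangular with respect to $L\oplus L^\perp$. Its absolute Jacobian is
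\[
\det(B^\top HB)=4\det H_0\,\det(B'^\top SB'),
\]
where $B'$ is the restriction of $B$ to $\{x,u\}^\perp$. For Haar $O$, the pair $(y,v)$ is uniformly rotated. Given this pair, $O$ restricts to a Haar isometry from $\{x,u\}^\perp$ onto $\{y,v\}^\perp$. Hence \eqref{e:polar} and Proposition~\ref{p:det}\eqref{p:det1} give
\begin{equation}\label{e:graph}
\int\E\big[\Psi(z_L(w),w)\sin\phi\big]dw=(n-1)\,\omega_n\omega_{n-1}\int\Psi\sin\phi\Big(\int_0^1\mathcal P_S(p)\,dp\Big)d\Theta.
\end{equation}

\emph{The cone.} Fix $g,h$. For $a,b,\lambda,\mu>0$ and unit vectors $e\perp g$ and $e'\perp h$, consider the configuration
\[
x=ag+be,\qquad u=\mu g-\lambda e,\qquad y=ae'+bh,\qquad v=\mu e'-\lambda h.
\]
Both constraints of $K$ are active at $z$, with gradients $(e,-h)$ and $(-g,e')$, and $(-u,v)=\lambda(e,-h)+\mu(-g,e')$. Therefore $z_K(w)=z$. In particular, $w$ determines $(a,b,\lambda,\mu,e,e')$, which ranges over a manifold of dimension $2n$.

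The derivatives of $w$ in $\lambda$ and $\mu$ are orthogonal vectors of length $\sqrt2$ that span $T'$. Those in $a$ and $b$ are $H(g,e')$ and $H(e,h)$, where $(g,e')$ and $(e,h)$ are orthogonal vectors of length $\sqrt2$ that span $T$. Those in $e$ and $e'$ are $bH+\lambda I$ and $aH+\mu I$, restricted to the two blocks of $E$. By Proposition~\ref{p:det}\eqref{p:det2}, the absolute Jacobian is thus
\[
4\det H_0\,\det\big(S\diag(bI,aI)+\diag(\lambda I,\mu I)\big)\ge4\det H_0\,\Delta^m\mathcal P_S(p),\qquad\Delta=a\lambda+b\mu,\quad p=\frac{b\mu}\Delta.
\]
(In the notation of \eqref{e:PRS}, $\tau+\eta=b/\lambda$, $\tau-\eta=a/\mu$, and $p=(\tau+\eta)/(2\tau)$.)

Write $(a,b)=r(\cos\theta,\sin\theta)$ and $(\mu,\lambda)=q(\cos(\phi-\theta),\sin(\phi-\theta))$. The type is then $(r,q,\phi)$, we have $\Delta=rq\sin\phi$, and $da\,db\,d\lambda\,d\mu=rq\,dr\,dq\,d\phi\,d\theta$. As $\theta$ runs from $\max\{0,\phi-\frac\pi2\}$ to $\min\{\phi,\frac\pi2\}$, the number $p=\sin\theta\cos(\phi-\theta)/\sin\phi$ runs from $0$ to $1$, with
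\[
0<\frac{dp}{d\theta}=\frac{\cos(2\theta-\phi)}{\sin\phi}\le\frac1{\sin\phi}.
\]
Integration over $e,e'$ has total mass $\omega_{n-1}^2$. After averaging over $g,h$, the two pairs are independently and uniformly rotated, whatever $\theta$ is. Restricting $w$ to the image of our parametrization, we obtain
\begin{equation}\label{e:cone}
\int\E\,\Psi(z_K(w),w)\,dw\ge\omega_{n-1}^2\int\Psi\sin\phi\Big(\int_0^1\mathcal P_S(p)\,dp\Big)d\Theta.
\end{equation}

\emph{Conclusion.} Combine \eqref{e:graph}, \eqref{e:cone}, and \eqref{e:const} for $\Psi=\Phi(z)\mathbf 1_{\|w\|\le\varepsilon}$, with $\Phi\ge0$ bounded and continuous. Divide by the volume of the ball and let $\varepsilon\to0$. The maps $z_C(\cdot)$ are continuous and the sine is lower semicontinuous in $(x,u)$. Fatou's lemma and dominated convergence therefore give \eqref{e:exact} for such $\Phi$. This is an inequality between finite measures, so it holds for all Borel $\Phi\ge0$. If $F$ is not $C^2$, mollify it. Strong convexity is preserved and the gradients converge uniformly, so the same limiting argument applies.

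In the general case, replace the graphs by cones one at a time. At step $j$, condition on the other constraints and minimize $F$ under them over all variables except $(x_j,y_j)$. The partial minimizer is Lipschitz in $(x_j,y_j)$. The resulting function is strongly convex, and its gradient is the partial gradient of $F$ at that minimizer, hence Lipschitz. Apply the case already proved with the test function $\Phi\prod_{i>j}\sigma_i$.
\end{proof}

The constant in \eqref{e:exact} does not depend on the smoothness or the strong convexity of $F$. This lets us remove both the smoothness assumption and the weight.

\begin{proposition}\label{p:transfer}
In Problem~\ref{prob:main}, let $F$ be $\ell$-Lipschitz, let $\delta,\varepsilon>0$ satisfy $\delta\varepsilon\le\ell$, and let $z_C$ minimize $F_\delta$ on $C$. For every Borel set $\mathcal A\subset\HH$,
\[
\PP(z_L\in\mathcal A)\le\Big(\frac{500\,k\ell d}{\delta\varepsilon}\Big)^k\,\PP\big(\dist(z_K,\mathcal A)\le\varepsilon\big).
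\]
\end{proposition}

\begin{proof}
Let $G=((F^*)_\eta)^*$ be a Moreau envelope with $\sup|G-F|\le\delta\varepsilon^2/64$. It is $\ell$-Lipschitz and has a Lipschitz gradient. Let $z_C(w)$ minimize $G_\delta-\scal w\cdot$ on $C\in\{L,K\}$. If $\|w\|\le\delta\varepsilon/4$, then $\|z_C(w)-z_C\|\le\varepsilon/2$ by \eqref{e:growth} and the Lipschitz dependence on $w$. Also $\delta\|z_C(w)\|\le\ell+\|w\|$, since $0\in C$. Hence the gradient of $G_\delta-\scal w\cdot$ at $z_C(w)$ has norm at most $3\ell$.

Fix $L$ and draw $w\sim\mathcal N(0,s^2I)$ with $s=\delta\varepsilon/(8\sqrt d)$. Then $\|w\|\le\delta\varepsilon/4$ with probability at least $3/4$. The point $z_L(w)$ is characterized in $L$ by $P_Lw=P_L\nabla G_\delta(z_L(w))$. The Lipschitz image of a proper subspace of $L$ is null in $L$, so $x_j\ne0$ almost surely. Given $P_Lw$, the point $z_L(w)$ is fixed, while the partial gradient $u_j$ of $G_\delta-\scal w\cdot$ in $x_j$ is Gaussian with covariance $s^2I/2$. Looking at one coordinate orthogonal to $x_j$, we see that $\dist(u_j,\R x_j)<s/(5k)$ has probability less than $1/(4k)$.

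Thus, with probability at least $1/2$, we have $\|w\|\le\delta\varepsilon/4$ and $\sigma_j\ge s/(15k\ell)$ for all $j$. For each $w$ with $\|w\|\le\delta\varepsilon/4$, apply Proposition~\ref{p:exact} to $G_\delta-\scal w\cdot$ and to the indicator of $\{\dist(\cdot,\mathcal A)\le\varepsilon/2\}$. Integrating in $w$ and using $2n_j\le d$ yields
\[
\tfrac12\big(s/(15k\ell)\big)^k\,\PP(z_L\in\mathcal A)\le(\pi d)^{k/2}\,\PP\big(\dist(z_K,\mathcal A)\le\varepsilon\big),
\]
and $240\sqrt\pi<500$.
\end{proof}

\begin{theorem}\label{t:main}
In Problem~\ref{prob:main}, let $F$ be $1$-Lipschitz. For $C\in\{L,K\}$ and $\kappa\ge0$, set
\[
v_C=\min_{C\cap\BB}F,\qquad\MM_C(\kappa)=\{z\in C\cap\BB\mid F(z)\le v_C+\kappa\}.
\]
\begin{enumerate}
\item\label{t:main1} If $\bar v$ is a median of $v_K$ and $t\in\,]0,1]$, then
\[
\PP(|v_L-\bar v|>3t)\le2\,(1500\,kd/t^2)^k\,e^{-(n-2)t^2/2}.
\]
\item\label{t:main2} Consider a sequence of instances with $k$ fixed, $n\to\infty$, and $d=O(n)$. For each instance, let $D\colon\HH\to\R$ be a deterministic $1$-Lipschitz function such that $D\ge\big|\|\cdot\|-r\big|$ for some $r\ge0$. If
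\begin{equation}\label{e:loc}
\sup_{\MM_C(\kappa)}D\to0\ \text{ in probability, for every deterministic sequence }\kappa\to0,
\end{equation}
holds for $C=K$, then it holds for $C=L$. Moreover, the diameter of $\MM_L(\kappa)$ then tends to $0$ in probability.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\delta>0$ and $\|w\|<1$, let $z_C(\delta,w)$ minimize $F_\delta+2\dist(\cdot,\BB)-\scal w\cdot$ on $C$. Normalizing a point outside $\BB$ strictly decreases this function. Hence
\begin{equation}\label{e:near}
z_C(\delta,w)\in\MM_C(\delta/2+2\|w\|).
\end{equation}

\ref{t:main1}: Apply Proposition~\ref{p:transfer} with $\ell=3$, $\delta=\varepsilon=t$, and $\mathcal A=\{|F-\bar v|>5t/2\}$. By \eqref{e:near},
\[
\PP(|v_L-\bar v|>3t)\le(1500\,kd/t^2)^k\,\PP(|v_K-\bar v|\ge t).
\]
By \eqref{e:rot}, $v_K$ is $1$-Lipschitz in $(g_j,h_j)_j$, so Theorem~\ref{t:levy} applies.

\ref{t:main2}: We first obtain an exponential bound. Fix $\varepsilon\in\,]0,1[$. By \eqref{e:loc} there is $t\in\,]0,\varepsilon/3[$ such that, for large $n$, $D\le\varepsilon/3$ on $\MM_K(5t)$ with probability at least $1/2$. In \eqref{e:rot} we have $R\MM_K(3t)\subset\MM_{K'}(5t)$. So Theorem~\ref{t:levy} gives $D\le2\varepsilon/3$ on $\MM_K(3t)$, except with probability $e^{-(n-2)t^2/2}$. Use \eqref{e:near} and Proposition~\ref{p:transfer} with $\ell=4$ and tolerance $t$. The prefactor is polynomial in $n$, so there is $c>0$ such that, for large $n$,
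\begin{equation}\label{e:exp}
(\forall\delta\in[1/n,t])(\forall w\in t\BB)\quad\PP\big(D(z_L(\delta,w))>\varepsilon\big)\le e^{-cn}.
\end{equation}

Next we show that randomly perturbed problems have nearly the same solution. Let $\kappa\to0$; we may assume $\kappa\ge1/n$. Set $s=\kappa^{1/2}$ and $\bar z=z_L(\kappa^{1/4},0)$. By \eqref{e:growth}, every $z\in\MM_L(7s)$ satisfies
\begin{equation}\label{e:shell}
\|z-\bar z\|^2\le\|z\|^2-\|\bar z\|^2+14\kappa^{1/4}\le2D(z)+2D(\bar z)+14\kappa^{1/4}.
\end{equation}
The convex function $\psi(w)=\max_{z\in L\cap\BB}\big(\scal w{z-\bar z}-F_\kappa(z)\big)$ is differentiable, with $\|\nabla\psi\|\le2$ and $\nabla\psi(w)=z_L(\kappa,w)-\bar z$ for $\|w\|<1$. Let $w\sim\mathcal N(0,s^2I/d)$ be independent of $L$, so that $\PP(\|w\|>3s)\le e^{-2d}$. By \eqref{e:near}--\eqref{e:shell}, for each $\varepsilon>0$ there is $c'>0$ such that $\PP(\|\nabla\psi(w)\|>\varepsilon)\le e^{-c'n}$ for large $n$. Consequently $\beta=(\E_w\|\nabla\psi(w)\|^2)^{1/2}$ tends to $0$ in probability. Also, with probability tending to one, $L$ satisfies
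\[
\PP_w(\|\nabla\psi(w)\|>\varepsilon)\le e^{-c'n/2}.
\]

Finally we pass to all near-minimizers. Fix such an $L$ and a constant $\theta>0$ with $\theta^2d\le c'n/4$. Translating $w$ by a vector of norm at most $\theta s$ has a likelihood ratio with second moment at most $e^{\theta^2d}$. By the Cauchy--Schwarz inequality, the last probability is at most $e^{-c'n/8}$ after any such translation. Convexity gives $\E_w\psi(w)\le\psi(0)+\E_w\scal w{\nabla\psi(w)}\le-v_L+s\beta$. Hence, for every unit vector $e$ and every $z\in\MM_L(\kappa)$,
\[
\theta s\scal e{z-\bar z}-v_L-\tfrac32\kappa\le\E_w\psi(w+\theta se)\le-v_L+s\beta+\theta s\big(\varepsilon+2e^{-c'n/8}\big).
\]
It follows that $\|z-\bar z\|\le\varepsilon+2e^{-c'n/8}+(\beta+\frac32s)/\theta$ on $\MM_L(\kappa)$. Since $\varepsilon$ is arbitrary and $D(\bar z)\to0$ in probability by \eqref{e:exp}, both claims follow.
\end{proof}

\begin{remark}
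\begin{enumerate}
\item Theorem~\ref{t:main} transfers values and solutions, as the CGMT does \cite{TOH}. For fixed $k$, the error in the value is $O(\sqrt{(\log d)/n})$, uniformly in $F$. Unlike Gordon's inequality, it makes no claim about nonconvex problems.
\item The weight in \eqref{e:exact} cannot be dropped. For $F(x,y)=\|x\|^2+\|y-c\|^2$ with $c\ne0$, the solution on $L$ always has $y=c/2$, whereas the solution on $K$ almost surely does not.
\end{enumerate}
\end{remark}

\section{Application to generalized linear models}\label{sec:4}

In this section, the inner products of $\R^N$ and $\R^M$ are divided by $N$ and $M$, respectively.

\begin{problem}\label{prob:glm}
Let $M,N\to\infty$ with $M/N\to\alpha\in\,]0,+\infty[$. Let $A=O_2^\top\Sigma O_1$, where $O_1,O_2$ are independent Haar matrices and $\Sigma\in\R^{M\times N}$ is deterministic, diagonal, nonnegative, and uniformly bounded. Let $x_1^*\in\R^N$ be deterministic, set $x_2^*=Ax_1^*$, and let the labels $\xi\in\R^M$ be a function of $x_2^*$ and of independent noise. Suppose that the empirical laws of the diagonal of $\Sigma^\top\Sigma$, of $x_1^*$, and of $(x_2^*,\xi)$ converge in $\mathsf W_2$, in probability, to the laws of $\Lambda$, $S_1$, and $(S_2,\Xi)$, where $\E\Lambda>0$ and $\rho_1=\E S_1^2>0$. Let $f_1(t)$ and $f_2(t;\xi)$ be continuous, convex in $t$, and of at most quadratic growth. The task is to
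\begin{equation}\label{e:glm}
\underset{x\in\R^N}{\rm minimize}\quad\mathcal R(x,Ax),\qquad\mathcal R(x_1,x_2)=\frac1N\Big(\sum_{i=1}^Nf_1(x_{1,i})+\sum_{i=1}^Mf_2(x_{2,i};\xi_i)\Big).
\end{equation}
\end{problem}

Necessarily $\PP(\Lambda>0)\le\alpha$ and $S_2\sim\mathcal N(0,\rho_2)$, where $\rho_2=\rho_1\E\Lambda/\alpha$. We set $\alpha_1=1$ and $\alpha_2=\alpha$, and write $f_2$ for the random function $f_2(\cdot\,;\Xi)$. Let $G_1,G_2,H_1,H\sim\mathcal N(0,1)$ and $S\sim\mathcal N(0,\rho_1)$ be independent of each other and of the variables above.

\begin{definition}
Given $Q_j,Q_j',s_j>0$, $s_j'\ge0$, and $m_j,m_j'\in\R$ for $j=1,2$, set $\chi_j=1/(Q_j+Q_j')$ and
\begin{equation}\label{e:XW}
X_j=\prox_{f_j/Q_j}\Big(\frac{m_jS_j+s_jG_j}{Q_j}\Big),\qquad W=\frac{(m_1'+\Lambda m_2')S+s_1'H_1+s_2'\sqrt\Lambda\,H}{Q_1'+\Lambda Q_2'}.
\end{equation}
These parameters \emph{solve Kabashima's system} if, for $j=1,2$ (with $\Lambda^0=1$),
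\begin{equation}\label{e:RS}
\begin{gathered}
\E[X_jG_j]=\chi_js_j,\qquad\alpha_j^{-1}\E\frac{\Lambda^{j-1}}{Q_1'+\Lambda Q_2'}=\chi_j,\\
\E[X_jS_j]=\alpha_j^{-1}\E[\Lambda^{j-1}WS]=\rho_j\chi_j(m_j+m_j'),\\
\E[X_j^2]=\alpha_j^{-1}\E[\Lambda^{j-1}W^2]=\chi_j^2\big(\rho_j(m_j+m_j')^2+s_j^2+s_j'^2\big).
\end{gathered}
\end{equation}
The model is \emph{conic} if, for some $\beta\in\R$, both functions $f_j(\beta S_j+\cdot)-f_j(\beta S_j)$ are almost surely positively homogeneous.
\end{definition}

After Gaussian integration by parts in the first equation, \eqref{e:RS} is the system of \cite[Theorem~1]{GAK}. There, $j=1,2$ are labelled $x,z$, while $(Q_j,m_j,s_j^2)$ and $(Q_j',m_j',s_j'^2)$ are $(\hat Q_1,\hat m_1,\hat\chi_1)$ and $(\hat Q_2,\hat m_2,\hat\chi_2)$.

\subsection{The limiting program}
We identify \eqref{e:RS} with the optimality conditions of a convex program in Hilbert space, a device used for Gaussian designs in \cite{MRSY,BK}. Let $\mathcal X_1$, $\mathcal X_2$, and $\mathcal W$ be the spaces of square integrable functions of $(S_1,G_1)$, $(S_2,\Xi,G_2)$, and $(\Lambda,S,H_1,H)$. We call these tuples the \emph{marks}. Let $T_1$ be the identity of $\mathcal W$. Define $T_2\colon\mathcal W\to\mathcal W\oplus\R$ and a unit vector $H_2$ by
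\[
T_2W=\big(\sqrt{\Lambda/\alpha}\,W,\,0\big),\qquad H_2=\big(\alpha^{-1/2}\mathbf 1_{\Lambda>0}H,\ \sqrt{1-\PP(\Lambda>0)/\alpha}\big).
\]
For $X\in\mathcal X_j$ and $Y$ in the target space of $T_j$, we use the orthogonal decompositions
\[
X=\mm(X)S_j+\av(X)G_j+X^\perp,\qquad Y=\mm(Y)T_jS+\av(Y)H_j+Y^\perp.
\]
The limiting form of the problem on $K$ is to minimize $\sum_j\alpha_j\E f_j(X_j)$ over $\mathcal X_1\times\mathcal X_2\times\mathcal W$ subject to
\begin{equation}\label{e:lim}
\mm(X_j)=\mm(T_jW),\qquad\|X_j^\perp\|\le\av(T_jW),\qquad\|(T_jW)^\perp\|\le\av(X_j)\qquad(j=1,2).
\end{equation}

\begin{proposition}\label{p:unique}
Suppose that the model is not conic and that Kabashima's system has a solution. Then this solution is unique, and \eqref{e:XW} is the only minimizer of the limiting program.
\end{proposition}

\begin{proof}
\emph{Optimality.} Set $a_j=\chi_js_j>0$ and $b_j=\chi_js_j'$. By \eqref{e:RS},
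\begin{equation}\label{e:tight}
\mm(X_j)=\mm(T_jW)=\chi_j(m_j+m_j'),\quad\av(X_j)=\|(T_jW)^\perp\|=a_j,\quad\av(T_jW)=\|X_j^\perp\|=b_j.
\end{equation}
Define $U_j=m_jS_j+s_jG_j-Q_jX_j$ and $V_j=Q_j'T_jW-m_j'T_jS-s_j'H_j$. Then \eqref{e:XW} says that $U_j\in\partial f_j(X_j)$ and $V_1+\alpha T_2^*V_2=0$. By \eqref{e:tight}, there is $\nu_j\in\R$ such that
\begin{equation}\label{e:UV}
U_j=\nu_jS_j+Q_j'a_jG_j-Q_jX_j^\perp,\qquad V_j=\nu_jT_jS+Q_j'(T_jW)^\perp-Q_jb_jH_j.
\end{equation}
For every feasible $(\bar X_1,\bar X_2,\bar W)$, the difference $\scal{U_j}{\bar X_j}-\scal{V_j}{T_j\bar W}$ equals
\begin{equation}\label{e:cert}
Q_j'\big[a_j\av(\bar X_j)-\scal{(T_jW)^\perp}{(T_j\bar W)^\perp}\big]+Q_j\big[b_j\av(T_j\bar W)-\scal{X_j^\perp}{\bar X_j^\perp}\big].
\end{equation}
Both brackets are nonnegative, and they vanish at $(X_1,X_2,W)$. Thus $\sum_j\alpha_j\scal{U_j}{\bar X_j-X_j}\ge0$, and $(X_1,X_2,W)$ is a minimizer.

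\emph{Uniqueness of the minimizer.} Let $(\bar X_1,\bar X_2,\bar W)$ be a minimizer. Then $U_j\in\partial f_j(\bar X_j)$ almost surely and the brackets in \eqref{e:cert} vanish. In particular, $(T_j\bar W)^\perp=(\av(\bar X_j)/a_j)(T_jW)^\perp$.

If $b_j=0$, then $X_j$ and $U_j$ are linear in $(S_j,G_j)$, so $f_j$ is almost surely quadratic with curvature $Q_j'>0$. Hence $\bar X_j=X_j$ and, for some $t_j\in\R$,
\begin{equation}\label{e:var0}
T_j(\bar W-W)=t_jH_j.
\end{equation}

If $b_j>0$, then also $\bar X_j^\perp=(\av(T_j\bar W)/b_j)X_j^\perp$. The linear isometry defined by $S_j\mapsto T_jS$, $a_jG_j\mapsto(T_jW)^\perp$, and $X_j^\perp\mapsto b_jH_j$ therefore sends $X_j,U_j,\bar X_j$ to $T_jW,V_j,T_j\bar W$. Its domain has the basis $(X_j,U_j,S_j)$. So, for some real $t_j,\beta_j,\gamma_j$,
\begin{equation}\label{e:var1}
\bar X_j-X_j=t_jX_j-\beta_jU_j-\gamma_jS_j,\qquad T_j(\bar W-W)=t_jT_jW-\beta_jV_j-\gamma_jT_jS.
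\end{equation}
Fix the marks other than $G_j$. As $G_j$ varies, $(X_j,U_j)$ runs continuously through the whole graph of $\partial f_j$. This graph is closed, so $U_j\in\partial f_j(\bar X_j)$ for every value of $G_j$. Hence, almost surely,
\begin{equation}\label{e:conj}
t_j(f_j^*)'(u)=\beta_ju+\gamma_jS_j\quad\text{wherever $f_j^*$ is differentiable.}
\end{equation}
Since $\av(U_j)>0$, with positive probability $f_j$ is not affine and $S_j\ne0$. So either $t_j=\beta_j=\gamma_j=0$, or $t_j\ne0$ and $\beta_j/t_j\ge0$.

It suffices to show that $t_1=0$, for then $\bar W=W$ and hence $\bar X_j=X_j$. Suppose $t_1\ne0$, and condition on $\Lambda=\lambda>0$. Each of $j=1,2$ expresses $\bar W-W$ as a linear form in $(S,H_1,H)$, through \eqref{e:var0} or \eqref{e:var1}. For $j=1$ the coefficient of $H_1$ is $t_1$ or $s_1'(t_1+\beta_1\lambda Q_2')/(Q_1'+\lambda Q_2')$, which is nonzero. For $j=2$ it vanishes if $b_1b_2=0$. Therefore $b_1b_2>0$, the forms $W,V_1,S$ are linearly independent, and
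\[
t_1W-\beta_1V_1-\gamma_1S=t_2W+\beta_2V_1/\lambda-\gamma_2S.
\]
Thus $t_1=t_2$, $\gamma_1=\gamma_2$, and $\lambda\beta_1+\beta_2=0$, which forces $\beta_1=\beta_2=0$. By \eqref{e:conj}, $f_j^*$ is affine with slope $\gamma_1S_j/t_1$ on its domain. The model is then conic, a contradiction.

\emph{Uniqueness of the parameters.} A second solution has the same $X_j,W,a_j,b_j$. Let $\bar U_j$ be its analogue of $U_j$. If $f_j$ is almost surely differentiable everywhere, then $\bar U_j=U_j$. Otherwise $b_j>0$, and \eqref{e:UV} gives $\bar U_j-U_j=tU_j+\beta X_j+\gamma S_j$. As above, almost surely $tf_j'(x)+\beta x+\gamma S_j=0$ wherever $f_j$ is differentiable. A nonzero $t$ would make $f_j$ a polynomial, so $t=\beta=\gamma=0$. Hence $U_j$ is unique, and so is $Q_j'=\av(U_j)/a_j$. The second equation of \eqref{e:RS} now determines $\chi_j$, and with it $Q_j,s_j,s_j'$. Finally, $m_j=\mm(U_j+Q_jX_j)$, and \eqref{e:tight} determines $m_j'$.
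\end{proof}

\subsection{The replica formula}

\begin{theorem}\label{t:kab}
Consider Problem~\ref{prob:glm}.
\begin{enumerate}
\item\label{t:kab1} Suppose that the model is not conic and that Kabashima's system has a solution. Then that solution is unique, and \eqref{e:glm} has a minimizer with probability tending to one. The minimal value converges in probability to $\E f_1(X_1)+\alpha\E f_2(X_2;\Xi)$. For every $\kappa\to0$, uniformly over all $x$ within $\kappa$ of the minimal value, the empirical laws of
\[
(x_1^*,x)\quad\text{and}\quad(x_2^*,\xi,Ax)
\]
converge in $\mathsf W_2$, in probability, to the laws of $(S_1,X_1)$ and $(S_2,\Xi,X_2)$.
\item\label{t:kab2} The hypotheses of \eqref{t:kab1} hold if the following three conditions are met:
\begin{enumerate}
\item[(a)] $f_1,f_2\ge0$, and $f_1(t)=0$ exactly when $t=0$.
\item[(b)] For every $m\in\R$, $f_2$ is almost surely differentiable at $mS_2$, and $f_2'(mS_2)$ is not almost surely a constant multiple of $S_2$.
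\item[(c)] $\Lambda$ is not almost surely constant. If $f_1$ is quadratic, $\Lambda$ is not almost surely constant on $\{\Lambda>0\}$ either.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{proof}
Item \ref{t:kab2} is proved in the Appendix, and uniqueness is Proposition~\ref{p:unique}. We prove the rest of \ref{t:kab1}.

\emph{Reduction to Problem~\ref{prob:main}.} Set $y_1^*=O_1x_1^*$ and $y_2^*=\Sigma y_1^*=O_2x_2^*$, and condition on $(y_1^*,x_2^*,\xi)$. Then the $O_j$ restrict to independent Haar isometries from $\{x_j^*\}^\perp$ onto $\{y_j^*\}^\perp$. This is Problem~\ref{prob:main} with $k=2$, in the space
\[
\HH=\big\{(x_1,y_1,x_2,y_2)\ \big|\ \scal{x_j}{x_j^*}=\scal{y_j}{y_j^*},\ j=1,2\big\},
\]
where $\HH_0$ is spanned by the two vectors $(x_j^*,y_j^*)$. With $\VV=\{z\in\HH\mid y_2=\Sigma y_1\}$, problem \eqref{e:glm} is the minimization of $\mathcal R$ on $L\cap\VV$.

Generate $g_j,h_j$ by projecting and normalizing standard Gaussian vectors, which changes them by $o(1)$. Let $h\in\R^N$ be $h_2$, truncated or padded with independent standard Gaussians. By the law of large numbers, the empirical laws of
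\[
(x_1^*,g_1),\qquad(x_2^*,\xi,g_2),\qquad(\diag\Sigma^\top\Sigma,y_1^*,h_1,h)
\]
converge in $\mathsf W_2$, in probability, to those of the marks. Passing to subsequences, we may assume almost sure convergence.

Take $y_1=h_1+\Sigma^\top h_2$, $y_2=\Sigma y_1$, and let $x_j$ be a large multiple of $g_j$ plus the multiple of $x_j^*$ required by $\HH$. All constraints of $K$ then hold with slack bounded below. After scaling, we get for large $N$ a point $z^\circ\in\VV$, of norm bounded by a deterministic constant, with $z^\circ+\BB\subset K$. Consequently there is a constant $c_0$ such that
\begin{equation}\label{e:reg}
(\forall C\in\{L,K\})(\forall z\in C)\quad\dist(z,C\cap\VV)\le c_0\dist(z,\VV).
\end{equation}
Indeed, for $K$ use the point $P_\VV z+\dist(z,\VV)z^\circ$, and for $L$ replace $(x_2,y_2)$ by $(Ax_1,\Sigma y_1)$.

Set $r^2=2\|X_1\|^2+2\|X_2\|^2$. By convexity and quadratic growth, $\mathcal R$ is $\ell$-Lipschitz on $(r+1)\BB$, with $\ell$ independent of $N$. Let $F$ be a convex $\ell$-Lipschitz extension of this restriction, plus $(c_0\ell+1)\dist(\cdot,\VV)$. Projection onto a closed convex cone does not increase norms, so \eqref{e:reg} gives
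\[
F(z)\ge\mathcal R(P_{C\cap\VV}z)+\dist(z,\VV)\qquad\text{on }C\cap(r+1)\BB.
\]
Thus, in this ball, $F$ on $C$ and $\mathcal R$ on $C\cap\VV$ have the same minimum, and their sets of $\kappa$-minimizers are within $c_0\kappa$ of each other.

Let $D(z)$ be the Euclidean norm of four numbers: the $\mathsf W_2$ distances from the empirical laws of $(x_1^*,x_1)$ and $(x_2^*,\xi,x_2)$ to the claimed limits, and the two differences $\|y_j\|-\|X_j\|$. Then $D$ is $1$-Lipschitz and $D\ge\big|\|\cdot\|-r\big|$.

\emph{The problem on $K$.} Approximate $(X_1,X_2,W)$ in $L^2$ by bounded continuous functions of the marks, and evaluate these at the empirical marks. Adding small multiples of $x_j^*$ and of $z^\circ$ gives a point of $K\cap\VV\cap(r+1)\BB$. Hence the upper limit of the minima is at most the value of the limiting program.

Conversely, take any sequence of $\kappa$-minimizers on this set, with $\kappa\to0$. Along a subsequence, the empirical laws of $x_1$, $x_2$, and $y_1$, each taken jointly with its marks, converge weakly. Denote the limit variables by $\hat X_1,\hat X_2,\hat W$. The squared marks are uniformly integrable, so inner products with the marks converge. Second moments are lower semicontinuous. So is $\mathcal R$, because $f_j$ is bounded below by a constant times the uniformly integrable function $-(1+\xi^2+|t|+|t\xi|)$.

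By Jensen's inequality, the conditional expectations of $\hat X_1,\hat X_2,\hat W$ given the marks satisfy \eqref{e:lim} and are optimal. By Proposition~\ref{p:unique}, they equal $X_1,X_2,W$. The constraints of $K$ and \eqref{e:tight} now give
\[
\limsup\max\{\|x_j\|^2,\|y_j\|^2\}\le\rho_j\mm(X_j)^2+a_j^2+b_j^2=\|X_j\|^2=\|T_jW\|^2.
\]
Hence $\hat X_j=X_j$ and all four norms converge, that is, $D\to0$. This proves \eqref{e:loc} for $K$.

\emph{Transfer.} After rescaling, Theorem~\ref{t:main}\eqref{t:main2} gives \eqref{e:loc} for $L$. So, with probability tending to one, all $\kappa$-minimizers of $\mathcal R$ on $L\cap\VV\cap(r+1)\BB$ have norm less than $r+\frac12$. By convexity, the ball constraint can then be removed without changing the minimum or the set of $\kappa$-minimizers. Convergence of the value follows from convergence in $\mathsf W_2$.
\end{proof}

\begin{remark}
\begin{enumerate}
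\item Condition (b) holds for the logistic and hinge losses with any labels in $\{-1,1\}$, since the derivative is bounded and not almost surely zero. It also holds for the square, Huber, absolute, and quantile losses when $\Xi-S_2$ is independent noise with a density. Condition (a) covers the $\ell_1$, ridge, and elastic net penalties at every positive strength.
\item Compared with \cite[Assumption~1 and Theorem~1]{GAK}, item \eqref{t:kab1} needs no strong convexity, coercivity, boundedness or concentration of the estimator, or analytic approximation, and it covers all near-minimizers. Compared with \cite{LS,TYR}, the loss is a general convex function. Our convergence is in probability, whereas that of \cite{GAK} is almost sure.
\item Conic models have to be excluded from Proposition~\ref{p:unique}: their set of limiting minimizers is invariant under dilations about $\beta(S_1,S_2,S)$. We do not address the positive-temperature or nonconvex cases of \cite{Kab}.
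\end{enumerate}
\end{remark}

\section{Appendix: Proof of Theorem~\ref{t:kab}\eqref{t:kab2}}

\begin{proof}
A nonnegative affine function is constant. So, by (a) and (b), $f_2$ is not affine with positive probability. A positively homogeneous function that is differentiable at $0$ is linear, so the model is not conic.

\emph{The limiting program has a minimizer.} It suffices to prove coercivity on the feasible cone. Suppose that feasible points have bounded objective and norms $R\to\infty$, and divide them by $R$. By (a), $X_1\to0$ in $L^1$, hence weakly in $L^2$. The constraints \eqref{e:lim} successively give
\[
W=bH_1+o(1),\quad\|X_1\|\le b+o(1),\quad X_2=aG_2+o(1),\quad a\ge b\|T_2H_1\|-o(1),
\]
where $b=\av(W)$ and $a=\av(X_2)$. The points have unit norm, so $a$ stays away from $0$. Along a subsequence, $f_2(RX_2)\to+\infty$ with positive probability. This contradicts Fatou's lemma.

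\emph{Multipliers.} Fix a minimizer, and set $a_j=\av(X_j)$ and $b_j=\av(T_jW)$. Slater's condition holds: take $W=H_1+\sqrt\Lambda H$ and $X_j$ a large multiple of $G_j$. Hence there are $\nu_j\in\R$, $\lambda_j,\mu_j\ge0$, and
\[
U_j=\nu_jS_j+\mu_jG_j+U_j^\perp\in\partial f_j(X_j),\qquad V_j=\nu_jT_jS-\lambda_jH_j+V_j^\perp,
\]
such that $V_1+\alpha T_2^*V_2=0$ and
\[
\|U_j^\perp\|\le\lambda_j,\qquad b_jU_j^\perp=-\lambda_jX_j^\perp,\qquad\|V_j^\perp\|\le\mu_j,\qquad a_jV_j^\perp=\mu_j(T_jW)^\perp.
\]
Moreover, $\|X_j^\perp\|=b_j$ if $\lambda_j>0$, and $\|(T_jW)^\perp\|=a_j$ if $\mu_j>0$. We will show that all $a_j$ and $\mu_j$ are positive, using the implications
\begin{align}
a_j=0<\mu_j\quad&\Rightarrow\quad b_j=0<\lambda_j,\label{e:I1}\\
\mu_j=0<a_j\quad&\Rightarrow\quad\lambda_j=0<b_j.\label{e:I2}
\end{align}
If \eqref{e:I1} failed, we would have $U_j+cX_j=c'S_j+\mu_jG_j$ with $c\ge0$. By monotonicity of $\partial f_j$, $X_j$ would be nondecreasing in $G_j$. It would be nonconstant, because $\partial f_j$ has bounded values. This gives $a_j>0$. Likewise, if \eqref{e:I2} failed, then $X_j+cU_j=c'S_j+a_jG_j$ with $c\ge0$. So $U_j$ would be nondecreasing in $G_j$, and nonconstant when $f_j$ is not affine. This gives $\mu_j>0$.

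\emph{Positivity of $\mu_2$.} Suppose $\mu_2=0$. Then $V_1=-\nu_2\Lambda S+\lambda_2\sqrt\Lambda H$, so $\lambda_1=0$. Also $\lambda_2+b_2>0$: otherwise \eqref{e:I2} gives $a_2=0$, so $X_2$ and $U_2$ are multiples of $S_2$, contradicting (b).

If $\mu_1=0$, then $V_1^\perp=0$, so $\lambda_2=\nu_2=0$ by (c). Hence $V_1=0$, $U_1=0$, and $X_1=0$ by (a). Then $W=b_1H_1$ and $b_2=0$, a contradiction.

If $\mu_1>0$, then $a_1>0$ by \eqref{e:I1}, and $W^\perp=(a_1/\mu_1)V_1^\perp$. Thus $b_2$ is a positive multiple of $\lambda_2$, and both are positive. By \eqref{e:I2}, $a_2=0$, so $T_2W\in\spn\{T_2S,H_2\}$. Comparing the coefficients of $H_1$ and $H$ shows that $b_1=0$ and that $\Lambda$ is constant on $\{\Lambda>0\}$. But $b_1=\lambda_1=0<a_1$ makes $f_1$ quadratic, contradicting (c).

\emph{Positivity of $a_2$, $a_1$, and $\mu_1$.} If $a_2=0$, then $X_2$ is a multiple of $S_2$ by \eqref{e:I1}. By (b), $U_2$ is then independent of $G_2$, contradicting $\mu_2>0$. So $a_2>0$. Whenever $a_j>0$, set
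\[
Q_j'=\mu_j/a_j,\qquad s_j'=Q_j'b_j+\lambda_j,\qquad m_j'=Q_j'\mm(X_j)-\nu_j,
\]
so that $V_j=Q_j'T_jW-m_j'T_jS-s_j'H_j$. For $j=2$ this gives
\begin{equation}\label{e:V1}
V_1=\Lambda(m_2'S-Q_2'W)+s_2'\sqrt\Lambda H.
\end{equation}
Here $s_2'>0$, since otherwise $X_2$ and $U_2$ are linear in $(S_2,G_2)$, contradicting (b).

If $a_1=0$, then $W\in\spn\{S,H_1\}$. By \eqref{e:V1}, $V_1^\perp\ne0$ and $\lambda_1=Q_2'b_1\E\Lambda$. So $\mu_1>0$, and \eqref{e:I1} is violated. Hence $a_1>0$.

If $\mu_1=0$, then \eqref{e:I2} gives $b_1>0$, $U_1=\nu_1S_1$, and $V_1=\nu_1S$. Since $X_1\ne0$, (a) gives $\nu_1\ne0$. Then \eqref{e:V1} forces $\Lambda>0$ almost surely and shows that $W$ does not depend on $H_1$. This contradicts $b_1>0$. Hence $\mu_1>0$.

\emph{The solution.} Now $Q_1',Q_2'>0$, and $V_1+\alpha T_2^*V_2=0$ gives $W$ the form \eqref{e:XW}. Define $\chi_j$ by the second equation of \eqref{e:RS} and set $Q_j=\chi_j^{-1}-Q_j'$. Then $Q_j>0$, because $0<\PP(\Lambda>0)\le\alpha$. We have $b_j=\chi_js_j'$, that is, $\lambda_j=Q_jb_j$. Whether or not $b_j$ vanishes, it follows that $U_j^\perp=-Q_jX_j^\perp$ and $\|X_j^\perp\|=b_j$. Therefore
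\[
U_j+Q_jX_j=m_jS_j+s_jG_j,\qquad m_j=\nu_j+Q_j\mm(X_j),\qquad s_j=a_j/\chi_j>0.
\]
So $X_j$ has the form \eqref{e:XW} and \eqref{e:tight} holds, which gives the remaining equations of \eqref{e:RS}.
\end{proof}

\end{document}
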